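\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}
\title{Small values of pairs of quadratic forms\\ in nine or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q_1,Q_2$ be real quadratic forms in $d\ge9$ variables. Suppose that their pencil contains a nondegenerate form, and that all its nonzero forms are indefinite of rank at least $3$. We determine exactly when $Q_1$ and $Q_2$ take simultaneously arbitrarily small values on $\Z^d-\{0\}$. The criterion is false for $d=8$. It implies Gorodnik's Oppenheim-type conjecture for pairs of quadratic forms, for all $d\ge9$. For systems of $t$ forms, we lower the rank bound in M\"uller's theorem from $8t$ to $4t$.
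\end{abstract}

\section{Introduction}

A nondegenerate indefinite real quadratic form in five or more variables takes arbitrarily small values at nonzero integer points. For multiples of rational forms this is Meyer's theorem. For all other forms it is the Oppenheim conjecture, which Margulis \cite{Ma} proved already in three variables. We consider the corresponding property of a system of real quadratic forms $Q_1,\dots,Q_t$ in $d$ variables:
\begin{equation}\label{small}
\forall\varepsilon>0\ \ \exists x\in\Z^d-\{0\}:\quad \max_j|Q_j(x)|<\varepsilon .
\end{equation}
The forms $Q_\gamma=\sum\gamma_jQ_j$, $\gamma\in\R^t-\{0\}$, are the {\bf members} of the pencil of the system. A form is {\bf rational} if its coefficients are.

Gorodnik \cite{Go} gave criteria for (\ref{small}) in two special positions of the quadrics $\{Q_j=0\}$: when they meet transversally in finitely many lines, and when they are tangent. He conjectured that, for $d$ sufficiently large, a pair of nondegenerate forms satisfies (\ref{small}) whenever every member is indefinite, has rank at least $3$, and is not rational.

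Cook \cite{Co} had treated diagonal pairs with algebraic coefficients for $d\ge9$. M\"uller \cite{M1,M2} proved (\ref{small}), and density of the values, for systems with a nonsingular real zero all of whose members are irrational and of rank greater than $8t$. To our knowledge this is the best general result on the conjecture. However large $d$ is, it leaves open the pairs having a member of rank between $3$ and $16$.

More is known for rational forms. Pairs in $d\ge9$ variables were treated by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}. Kim and Yeon \cite{KY} recently obtained an asymptotic formula for smooth complete intersections of $t$ rational quadrics with $d>4t$, improving on Rydin Myerson \cite{RM}.

Our main result is a criterion with no irrationality hypothesis. We write $\Rad(Q)$ for the radical of $Q$.

\begin{thm}\label{main}
Let $Q_1,Q_2$ be real quadratic forms in $d\ge9$ variables. Suppose that some member is nondegenerate, and that every member is indefinite of rank at least $3$. Then (\ref{small}) fails iff there is a rational member $Q$ such that
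\begin{enumerate}
\item[(i)] every rational zero of $Q$ lies in $\Rad(Q)$, and
\item[(ii)] the members not proportional to $Q$ are definite on $\Rad(Q)$.
\end{enumerate}
\end{thm}

By Meyer's theorem, such a form $Q$ has rank $3$ or $4$. Thus (\ref{small}) always holds when all members have rank at least $5$. It also holds when no member is rational:

\begin{cor}\label{conj}
Gorodnik's conjecture is true for every $d\ge9$.
\end{cor}

\begin{remark}
Neither $9$ nor $3$ can be lowered in Theorem \ref{main}.

Let $d=8$. Over $\R$, the real and imaginary parts of $z_1^2+\dots+z_4^2$ span a pencil whose members all have signature $(4,4)$. Over $\Q_3$, two copies of $x_1^2+x_2^2-3x_3^2-3x_4^2$ in disjoint variables have no nontrivial common zero. Both properties are open, so by weak approximation some rational pair has both. For this pair (\ref{small}) fails, although every member is nondegenerate.

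For any $d\ge4$, the pair
$$x_1^2-(1+\sqrt2)^2x_2^2,\qquad -x_1^2-x_2^2+\sqrt2\,x_3^2+x_4^2+\dots+x_d^2$$
has only indefinite irrational members. It fails (\ref{small}) because $1+\sqrt2$ is badly approximable.

We do not know whether Corollary \ref{conj} holds for $5\le d\le8$; see Section 3.
\end{remark}

As in \cite{Go}, let $\Delta$ be the set of $g\in{\rm GL}(d,\R)$ for which $(Q_1\circ g,Q_2\circ g)$ satisfies (\ref{small}).

\begin{cor}\label{delta}
Under the hypotheses of Theorem \ref{main}, $\Delta={\rm GL}(d,\R)$ unless some member of rank $k\le4$ satisfies (ii). In that case the complement of $\Delta$ is a nonempty countable union of submanifolds of dimension $d^2-kd+\binom k2+1$.
\end{cor}

Pencils without members of small rank are handled by the following improvement of M\"uller's theorem.

\begin{thm}\label{many}
Let $Q_1,\dots,Q_t$ be real quadratic forms with a nonsingular common real zero. Assume that either
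\begin{enumerate}
\item[(a)] every member has rank greater than $4t$, or
\item[(b)] $t=2$, every member has rank at least $5$, and some member has rank at least $9$.
\end{enumerate}
Assume also that a basis of the rational forms in the pencil has a nonsingular common zero over every $\Q_\ell$. Then (\ref{small}) holds. If no member is rational, the values of the system on $\Z^d$ are dense in $\R^t$.
\end{thm}

The results are proved in Section 2, and Section 3 lists questions that remain.

\section{Proofs}

Theorem \ref{many} is proved by the circle method. Following G\"otze \cite{Gz} and \cite{BGHM}, we bound exponential sums by heights of lattices, and we average the heights by the method of Eskin, Margulis and Mozes \cite{EMM}. Kim and Yeon \cite{KY} use this scheme for smooth rational systems, including for the convergence of the singular series. In place of their smoothness assumption we use Lemma \ref{linear}, a linear version of the repulsion argument of \cite{BG,M1,RM}.

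If $Q_1$ has rank $3$ or $4$, that scheme breaks down, and the stabilizer of the pair may be compact. We then distinguish three cases. When $Q_2$ is degenerate on $\Rad(Q_1)$, we use Ratner's theorem (Lemma \ref{degen}). When $\Rad(Q_1)$ is irrational, we apply the circle method to $Q_2$ alone, on thin boxes where $Q_1$ is small, and average over the boxes (Lemma \ref{irr}). When $\Rad(Q_1)$ is rational, we correct a multiple of a solution of $|Q_1|<\varepsilon$ by a vector in the radical (Lemma \ref{rat}).

We identify a form with a symmetric matrix by $Q(x)=\frac12\langle Qx,x\rangle$, and put $e(z)=e^{2\pi iz}$. The letter $\delta$ in an exponent denotes an arbitrarily small positive number. Implied constants may depend on $\delta$, on the forms, and on fixed weights and bounded sets, but never on the large parameter $T$.

For a lattice $\Lambda\subset\R^N$ and a subspace $W$ spanned by vectors of $\Lambda$, let $|W|=|W|_\Lambda$ be the covolume of $W\cap\Lambda$ in $W$, with $|0|=1$. Put $\hgt(\Lambda)=\max_W|W|^{-1}$. By \cite[Lemma 5.6]{EMM},
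\begin{equation}\label{submod}
|W\cap W'|\cdot|W+W'|\le|W|\cdot|W'|.
\end{equation}
For a $d\times d$ matrix $g$ with $\det g>0$, let $g^*$ be its transposed inverse, and define
$$\Lambda(g,Q)=\{(gx,\,g^*(Qx-m)):x,m\in\Z^d\}.$$
We identify rational subspaces of the $(x,m)$-space with their images.

For a rational matrix $A$, let $W_A=\{(x,Ax)\}$, and let $\den(A)$ be the index of $\{x\in\Z^d:Ax\in\Z^d\}$ in $\Z^d$. Write $[E]=\det(I+E^{\top}E)^{1/2}$. Then $[E]\ge\max(1,\|E\|)$, and a bounded change of $E$ changes $[E]$ by a bounded factor. We have
\begin{equation}\label{graph}
|W_A|_{\Lambda(g,Q)}=\den(A)\cdot\det g\cdot[g^*(Q-A)g^{-1}].
\end{equation}
For a rational form $A$, let $G(A)$ be the mean value of the periodic function $e(A(x))$ on $\Z^d$. Expanding $|G(A)|^2$ gives $|G(A)|\le\den(A)^{-1/2}$.

The first two lemmas concern exponential sums with a weight $w\in C_c^\infty(\R^d)$.

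\begin{lem}\label{weyl}
Uniformly in $g$, $Q$ and $\xi\in\R^d$,
$$\sum_{x\in\Z^d+\xi}w(gx)e(Q(x))\ll(\det g)^{-1/2}\hgt(\Lambda(g,Q))^{1/2}.$$
\end{lem}

\begin{proof}
The squared modulus of the sum is at most
$$\sum_{y\in\Z^d}\Big|\sum_xw(gx+gy)\overline{w(gx)}\,e(\langle Qy,x\rangle)\Big|,$$
and only terms with $\|gy\|\ll1$ occur. By Poisson summation in $x$, this is $\ll(\det g)^{-1}\sum_{v\in\Lambda}(1+\|v\|)^{-2d-1}$, where $\Lambda=\Lambda(g,Q)$. By Minkowski's second theorem, $\Lambda$ has $\ll R^{2d}\hgt(\Lambda)$ points of norm at most $R$, for $R\ge1$. The lemma follows.
\end{proof}

We call $g$ {\bf $X$-fine} if $\|g^*m\|\ge X$ for all $m\in\Z^d-\{0\}$.

\begin{lem}\label{fine}
Let $g$ be $X$-fine, with $X$ large.
\begin{enumerate}
\item[(i)] $\|g^*Mg^{-1}\|\gg X^2$ for every integer matrix $M\ne0$.
\item[(ii)] At most one $W$ satisfies $|W|_{\Lambda(g,Q)}\le X^{1/2}\det g$. Such a $W$ equals $W_A$ for a rational symmetric $A$.
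\item[(iii)] Fix a rational form $A$, and let $E=(Q-A)\circ g^{-1}$ stay in a bounded set. Then, as $X\to\infty$,
$$\det g\sum_{x\in\Z^d}w(gx)e(Q(x))=G(A)\int w(v)e(E(v))\,dv+o(1).$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) By transference, $g\Z^d$ contains $d$ independent vectors of norm $\ll1/X$. One of them, $gx$, has $Mx\ne0$, and then $\|g^*Mx\|\ge X$.

(ii) Let $\Gamma_0=\{m\in\Z^d:(0,m)\in W\}$, and let $\Gamma_1$ be the projection of $W\cap\Z^{2d}$ to the $x$-space. Denote their ranks by $i$ and $j$. Then $|W|$ is at least the product of the covolumes of $g^*\Gamma_0$ and $g\Gamma_1$. The first is $\gg X^i$ by Minkowski's theorem. The second is at least $\det g$ times the covolume of $g^*(\Gamma_1^\perp\cap\Z^d)$, hence $\gg X^{d-j}\det g$. So $i=0$ and $j=d$, that is, $W=W_A$.

By (\ref{graph}), $\den(A)$ and $\|g^*(Q-A)g^{-1}\|$ are at most $X^{1/2}$. Let $A'$ be $A^\top$, or the matrix of a second such subspace. Multiplying $A-A'$ by a positive integer not exceeding $X$ gives an integer matrix $M$ with $\|g^*Mg^{-1}\|\le2X^{3/2}$. By (i), $A=A'$.

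(iii) Apply Poisson summation on the residue classes modulo $2\den(A)$. The nonzero frequencies belong to a lattice whose minimum is $\gg X$, so they contribute $o(1)$.
\end{proof}

The next two lemmas turn estimates for single subspaces into estimates for heights. They are variants of arguments in \cite{EMM} and \cite{KM}. Divide a cube in $\R^l$ into $L^l$ equal cubes, called its children, and repeat this indefinitely.

\begin{lem}\label{tree}
Let $\Lambda\subset\R^N$ be a lattice. For each cube $C$ of the subdivision, let $F_C$ be a positive function on the subspaces spanned by vectors of $\Lambda$, such that $\Phi_C=\max_WF_C(W)^{-1}$ exists. Suppose that, for some $B\ge1$ and $c,s>0$,
\begin{enumerate}
\item[(a)] $F_C(W\cap W')F_C(W+W')\le BF_C(W)F_C(W')$;
\item[(b)] $B^{-1}\le F_{C'}(W)/F_C(W)\le B$ for every child $C'$ of $C$;
\item[(c)] the mean of $F_{C'}(W)^{-s}$ over the children of $C$ is at most $cF_C(W)^{-s}$.
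\end{enumerate}
Then the mean of $\Phi_C^s$ over the $m$-th generation is $\ll_{N,B,s}((N+1)c)^m\Phi_{C_0}^s$, where $C_0$ is the initial cube.
\end{lem}

\begin{proof}
Put $\theta=(2B)^{-3}$ and $\phi_C(W)=\theta^{j(N-j)}/F_C(W)$, where $j=\dim W$. Let $\Psi_C=\max\phi_C$, so that $\Psi_C\asymp\Phi_C$. Call $W$ leading if $\phi_C(W)\ge B^{-2}\Psi_C$. Two distinct leading subspaces of equal dimension would give, by (a),
$$\phi_C(W\cap W')\phi_C(W+W')\ge\theta^{-2}B^{-5}\Psi_C^2>\Psi_C^2.$$
So there are at most $N+1$ leading subspaces. By (b), $\Psi_{C'}$ is attained at one of them. By (c), the mean of $\Psi_{C'}^s$ is at most $(N+1)c\,\Psi_C^s$. Now iterate.
\end{proof}

\begin{lem}\label{moment}
Let $a_T$ $(T>0)$ be a multiplicative one-parameter subgroup of ${\rm GL}(N,\R)$, and let $u_\gamma$ $(\gamma\in\R^l)$ be a unipotent representation of $\R^l$, with $a_Tu_\gamma a_T^{-1}=u_{T^\lambda\gamma}$ for some $\lambda>0$. Let $\Omega\subset\R^l$ be a cube. The following estimates are uniform in $T\ge1$ and in the lattice $\Lambda$.
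\begin{enumerate}
\item[(i)] Suppose that $\int_{\|\gamma\|_\infty\le1}\|a_Tu_\gamma v\|^{-s}d\gamma\ll T^\kappa\|v\|^{-s}$ for all $T\ge1$ and all nonzero decomposable $v\in\bigwedge\R^N$. Then
$$\int_\Omega\hgt(a_Tu_\gamma\Lambda)^sd\gamma\ll T^{\kappa+\delta}\hgt(\Lambda)^s.$$
\item[(ii)] For some $s_0\in(0,\frac12)$ depending only on $N$ and $l$,
$$\int_\Omega\hgt(a_Tu_\gamma\Lambda)^{s_0}d\gamma\ll T^\delta\max_W\Big(\sup_{\gamma\in\Omega}|W|_{a_Tu_\gamma\Lambda}\Big)^{-s_0}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $\Omega$ has side $1$. For a cube $C$ of generation $m$ with centre $\gamma_C$, let $F_C(W)$ be the covolume of $W$ in $a_{L^{m/\lambda}}u_{\gamma_C}\Lambda$. Passing to a child multiplies this lattice by $a_{L^{1/\lambda}}u_\gamma$, where $\gamma$ runs over a grid of mesh $1/L$ in $[-\frac12,\frac12]^l$. Moving $\gamma$ by $O(1/L)$ changes this matrix by a bounded left factor, so the mean over the grid is comparable with the integral. Hence Lemma \ref{tree} applies, by (\ref{submod}), with $c=c_0L^{\kappa/\lambda}$ and $c_0$ independent of $L$. Take $m$ with $L^m\asymp_LT^\lambda$. On a cube $C$ of generation $m$ we have $\hgt(a_Tu_\gamma\Lambda)\asymp_L\Phi_C$. Finally, $((N+1)c_0)^m\ll T^\delta$ if $L$ is large.

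(ii) Put $F_C(W)=\sup_{\gamma\in C}|W|_{a_Tu_\gamma\Lambda}$. The covolume is the norm of a polynomial map of $\gamma$ of bounded degree. For such maps $P,P'$ and any cube $C$, Remez's inequality gives
$$\sup_C\|P\|\,\sup_C\|P'\|\ll\sup_C\big(\|P\|\,\|P'\|\big),\qquad \sup_C\|P\|\ll_L\sup_{C'}\|P\|.$$
It also shows that the mean of $\|P\|^{-s_0}$ over $C$ is $\ll(\sup_C\|P\|)^{-s_0}$ when $s_0$ is small. So Lemma \ref{tree} applies with $c$ independent of $L$, and we conclude as in (i).
\end{proof}

In Lemmas \ref{linear} and \ref{minor} we assume (a) or (b) of Theorem \ref{many}, and fix $s$ with $\frac{2t}{4t+1}<s<\frac12$. On $\R^{2d}$, put
$$a_T(x,\xi)=(x/T,T\xi),\qquad n_\gamma(x,\xi)=(x,\xi+Q_\gamma x).$$
Thus $\Lambda(T^{-1}I,Q_\gamma)=a_Tn_\gamma\Z^{2d}$.

\begin{lem}\label{linear}
For all decomposable $v\in\bigwedge\R^{2d}$ of norm $1$,
$$\int_{\|\gamma\|_\infty\le1}\|a_Tn_\gamma v\|^{-s}d\gamma\ll T^{sd-2t}.$$
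\end{lem}

\begin{proof}
We may assume that $T$ is large. Let $W$ be the subspace defined by $v$, and $j$ its dimension. The singular values $\lambda_1,\dots,\lambda_j$ of $a_Tn_\gamma|_W$ satisfy $T^{-1}\ll\lambda_i\ll T$, and their product is $\|a_Tn_\gamma v\|$. Fix a small $c>0$. For $1\le z\le cT^2$ put
$$\nu_\gamma(z)=\tfrac{d-j}2+\#\{i:T\lambda_i>z\}.$$
This function is nonincreasing in $z$, and
\begin{equation}\label{nu}
\log\big(T^d\|a_Tn_\gamma v\|\big)=\int_1^{cT^2}\nu_\gamma(z)\frac{dz}z+O(1).
\end{equation}
The singular vectors with $T\lambda_i\le z$ span a subspace $W_\gamma(z)\subset W$ of dimension $\frac{d+j}2-\nu_\gamma(z)$. On it, $\|\xi+Q_\gamma x\|\le zT^{-2}\|(x,\xi)\|$. As $c$ is small, this implies $\|(x,\xi)\|\ll\|x\|$. Hence $\dim W_\gamma(z)\le d$, that is, $\nu_\gamma(z)\ge\frac{j-d}2$. Also $\nu_\gamma(z)\ge\frac{d-j}2$, so $\nu_\gamma\ge0$.

The space $W_\gamma(z)\cap W_{\gamma'}(z)$ has dimension at least $d-\nu_\gamma(z)-\nu_{\gamma'}(z)$. It projects injectively to the $x$-space, and on it $\|Q_{\gamma-\gamma'}x\|\ll zT^{-2}\|x\|$. For an integer $\rho\le d$, let $z_\rho(\gamma)$ be the least $z\in\{1,2,4,\dots\}$ such that $z>cT^2$ or $\nu_\gamma(z)<\rho/2$. We have shown:
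\begin{quote}
if $z_\rho(\gamma),z_\rho(\gamma')\le z$, then the $\rho$-th largest singular value of $Q_{\gamma-\gamma'}$ is $\ll zT^{-2}$.
\end{quote}

In case (a), take $\rho=4t+1$. This singular value is $\gg\|\gamma-\gamma'\|$, so the set $\{z_\rho=z\}$ has measure $\ll z^tT^{-2t}$. On that set $T^d\|a_Tn_\gamma v\|\gg z^{\rho/2}$ by (\ref{nu}). The sum of $z^{t-s\rho/2}$ over the powers of $2$ converges, which proves the estimate.

In case (b), we may assume that $Q_2$ has rank at least $9$. Consider the set where $z_5=z$ and $z_9=z'$; here $z'\le z$. Its diameter is $\ll zT^{-2}$, and its fibres over $\gamma_1$ have diameter $\ll z'T^{-2}$. So its measure is $\ll zz'T^{-4}$. On this set, (\ref{nu}) gives $T^d\|a_Tn_\gamma v\|\gg z'^{\,9/2}(z/z')^{5/2}$. It remains to note that, over the powers of $2$,
$$\sum_{z'\le z}z^{1-5s/2}z'^{\,1-2s}\ll\sum_zz^{2-9s/2}<\infty.\qedhere$$
\end{proof}

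Put $H_T(\gamma)=T^{-d}\hgt(a_Tn_\gamma\Z^{2d})$. For a bounded set $\Omega\subset\R^t$ and any real symmetric matrix $A$, we obtain
\begin{equation}\label{two}
\int_\Omega H_T^s\,d\gamma\ll T^{-2t+\delta},\qquad\int_\Omega[T^2(Q_\gamma-A)]^{-s}d\gamma\ll T^{-2t}.
\end{equation}
The first bound follows from Lemma \ref{moment}(i). The second is Lemma \ref{linear} applied to the graph of $-A$, and it is uniform in $A$.

\begin{lem}\label{minor}
Let $\Omega$ be bounded and $\varepsilon_0>0$. There are $R>0$ and a finite set $Z$ of points $\gamma_0$ with $Q_{\gamma_0}$ rational such that, for all large $T$,
$$\int_{\{\gamma\in\Omega:\ \dist(\gamma,Z)>R/T^2\}}H_T^{1/2}\,d\gamma\le\varepsilon_0T^{-2t}.$$
Moreover, $\sum|G(Q_{\gamma_0})|<\infty$, the sum being over all $\gamma_0\in\Omega$ with $Q_{\gamma_0}$ rational.
\end{lem}

\begin{proof}
By (\ref{two}), the region $H_T\le T^{-1/2}$ contributes $\ll T^{-2t+\delta-(1/2-s)/2}$, which is negligible. Elsewhere, Lemma \ref{fine}(ii) with $X=T$ gives a rational form $A$ with
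$$H_T(\gamma)^{-1}=\den(A)\,[T^2(Q_\gamma-A)]\le T^{1/2}.$$
By (\ref{two}), each $A$ contributes $\ll\den(A)^{-1/2}T^{-2t}$.

We count the forms $A$ that occur and satisfy $D\le\den(A)<2D$, where $1\le D\le T^{1/2}$. For each of them choose $\gamma_A\in\Omega$ with $\|Q_{\gamma_A}-A\|\le T^{-3/2}$. Distinct forms $A$ differ by at least $(2D)^{-2}$, so balls of some radius $\asymp D^{-2}$ about the points $\gamma_A$ are disjoint. On these balls $H_D\gg D^{-1}$ by (\ref{graph}). Applying (\ref{two}) \emph{at the scale $D$}, we see that the number of these forms is $\ll D^{s+\delta}$. Since $s<\frac12$, this proves the last assertion. It also shows that the forms with $\den(A)>D_0$ contribute at most $\frac13\varepsilon_0T^{-2t}$ if $D_0$ is large.

The remaining forms $A$ lie in a finite set independent of $T$. For large $T$, only those of the shape $Q_{\gamma_0}$ can occur, and we let $Z$ consist of these $\gamma_0$. If $\|\gamma-\gamma_0\|>R/T^2$, then $[T^2(Q_\gamma-Q_{\gamma_0})]\gg R$. So, by (\ref{two}), each of these forms contributes $\ll R^{s-1/2}T^{-2t}$. Take $R$ large.
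\end{proof}

To detect inequalities we use a real Schwartz function $\varphi$ such that $\widehat\varphi$ has compact support, $\widehat\varphi(0)>0$, and $\varphi(z)\le0$ for $\|z\|\ge\varepsilon$. An example is $(\varepsilon^2-\|z\|^2)|\varphi_0(Lz)|^2$, where $0\ne\widehat\varphi_0\in C_c^\infty$ and $L$ is large. To detect equations we use a continuous compactly supported function $\chi$ whose integer translates sum to $1$.

\begin{proof}[Proof of Theorem \ref{many}]
Let $w\ge0$ be supported in a small neighbourhood of the nonsingular real zero, and positive at that zero. The image of $w(v)\,dv$ under $(Q_1,\dots,Q_t)$ has a smooth compactly supported density, whose value at $0$ is
$$J=\int_{\R^t}\int w(v)e(Q_b(v))\,dv\,db>0.$$
Put $S(\gamma)=\sum_xw(x/T)e(Q_\gamma(x))$, and let $\psi\in C_c(\R^t)$. Near the set $Z$ we apply Lemma \ref{fine}(iii). Elsewhere we apply Lemma \ref{minor} and the bound $S\ll T^dH_T^{1/2}$ of Lemma \ref{weyl}. Letting $T\to\infty$, and then enlarging $Z$ and $R$, we get
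\begin{equation}\label{limit}
\lim_{T\to\infty}T^{2t-d}\int\psi(\gamma)S(\gamma)\,d\gamma=J\sum_{Q_{\gamma_0}\text{ rational}}\psi(\gamma_0)G(Q_{\gamma_0}).
\end{equation}

Change the basis of the pencil so that $Q_1,\dots,Q_\tau$ have integer coefficients and span its rational forms. Take $\psi(\gamma',\gamma'')=\chi(\gamma')\widehat\varphi(\gamma'')$ on $\R^\tau\times\R^{t-\tau}$. The integral in (\ref{limit}) is then the sum of $w(x/T)\varphi(Q_{\tau+1}(x),\dots,Q_t(x))$ over the integer zeros of $Q_1,\dots,Q_\tau$. The right side is $J\widehat\varphi(0)\mathfrak S$, where
$$\mathfrak S=\sum_{\gamma'\in\Q^\tau/\Z^\tau}G(Q_{(\gamma',0)})$$
is the usual singular series. It converges absolutely, so it is the product of the local densities. It is positive, since by Hensel's lemma a nonsingular $\ell$-adic zero makes the density at $\ell$ positive. This proves (\ref{small}). If $\tau=0$, we may replace $\varphi$ by any translate, which proves density.
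\end{proof}

We now turn to members of small rank. Until the end of Lemma \ref{rat}, the pair satisfies the hypotheses of Theorem \ref{main}, and $Q_1$ has rank $k\in\{3,4\}$. Put
$$K=\Rad(Q_1),\qquad n=\dim K=d-k\ge5,\qquad p=Q_2|_K.$$
Adding a multiple of $Q_1$ to $Q_2$ does not change $p$.

\begin{lem}\label{degen}
If $p$ is degenerate, then (\ref{small}) holds.
\end{lem}

\begin{proof}
We may take $Q_2$ nondegenerate. Let $B$ be its bilinear form, and choose $f\in K-\{0\}$ with $B(f,K)=0$. For $y\in K$ define
$$X_yx=B(x,f)y-B(x,y)f.$$
Then $X_yX_{y'}x=-B(y,y')B(x,f)f$, and $U=\{\exp X_y:y\in K\}$ is an abelian unipotent group. It preserves $Q_2$. It also preserves $Q_1$, since each $X_y$ maps into $K$. If the orbit $U\Z^d$ is unbounded in the space of lattices, Mahler's criterion gives $u_i\in U$ and $x_i\in\Z^d-\{0\}$ with $u_ix_i\to0$, and (\ref{small}) follows.

Suppose that the orbit is bounded. By Ratner's theorem \cite{Ra} and \cite[Proposition 3.2]{S1}, its closure is $\mathbf G(\R)^\circ\Z^d$, where $\mathbf G$ is the smallest algebraic $\Q$-group containing $U$. This orbit is compact, so the rational Lie algebra $\mathfrak g$ of $\mathbf G$ has no nonzero nilpotent matrix. Hence $\mathbf G$ is reductive, and by minimality it is semisimple.

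Some irreducible $\mathfrak g_\C$-submodule $M\subset\C^d$ contains a vector $x$ with $B(x,f)\ne0$. As $n>d/2$, there is $y_0\in K$ with $B(y_0,y_0)\ne0$. Applying $X_{y_0}^2$ to $x$ shows that $f\in M$. Applying all $X_y$ then shows that $K\subset M$. Thus $M$ is the only irreducible submodule of dimension greater than $d/2$, so it is defined over $\Q$. A rational complementary submodule is killed by every $X_y$, and hence, by minimality, by $\mathfrak g$. So $\mathfrak g\subset\mathfrak{sl}(M)$.

The element $X_{y_0}$ has rank at most $2$ and nonzero square, so its Jordan type is $(3,1,\dots,1)$. By the Jacobson--Morozov theorem, $\mathfrak g_\C$ contains a conjugate of ${\rm diag}(1,0,\dots,0,-1)$. A semisimple irreducible subalgebra of $\mathfrak{sl}(M)$ containing such an element is $\mathfrak{sl}(M)$, $\mathfrak{so}(M)$ or $\mathfrak{sp}(M)$ (Kostant; see \cite[Theorem 1.2]{Ka}). In the last two cases the invariant form is unique up to a scalar, so it can be taken rational. In the orthogonal case it is indefinite, because $X_{y_0}$ is real and nilpotent, and so it is isotropic over $\Q$ by Meyer's theorem. In all three cases $\mathfrak g$ contains a nonzero nilpotent matrix, a contradiction.
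\end{proof}

From now on $p$ is nondegenerate. If it is definite, we assume that it is positive. Let $V$ be the orthogonal complement of $K$ with respect to $Q_2$, and put $q=Q_1|_V$.

We claim that if $p$ is positive definite, then $Q_2(f)<0$ for some $f\in V$ with $q(f)=0$. Suppose not, and let $x,y\in V$ satisfy $q(x)>0>q(y)$. In suitable coordinates $(a,b)$ on their span, $q=ab$ and $Q_2=c_1a^2+c_2ab+c_3b^2$, where $c_1,c_3\ge0$. Hence $Q_2(x)/q(x)\ge c_2\ge Q_2(y)/q(y)$. It follows that $Q_2-\lambda q\ge0$ on $V$ for some $\lambda$. Then $Q_2-\lambda Q_1$ is semidefinite, contrary to hypothesis.

Choose a basis $f_1,\dots,f_k$ of $V$ in which $q=v_1v_k+q_0(v_2,\dots,v_{k-1})$ and $q(f_2)\ne0$. If $p$ is positive definite, we also require $Q_2(f_1)<0$. Let $V_0$ be the span of $f_2,\dots,f_{k-1}$. For $r\in V_0$, define $h_T,u_r\in{\rm SO}(q)$ by
\begin{align*}
h_T&:\ f_1\mapsto T^{-1}f_1,& v&\mapsto v,& f_k&\mapsto Tf_k,\\
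u_r&:\ f_1\mapsto f_1+r-q_0(r)f_k,& v&\mapsto v-\langle q_0r,v\rangle f_k,& f_k&\mapsto f_k,
\end{align*}
where $v\in V_0$. Then $h_Tu_rh_T^{-1}=u_{Tr}$. Put $f(r)=u_{-r}f_1$, and let $\Omega\subset V_0$ be a cube centred at $0$. On $\R^d=V\oplus K$ put
$$g_r=h_Tu_r\oplus T^{-1},\qquad \Lambda_T(\beta)=\Lambda(1\oplus T^{-1},\beta Q_2).$$
Note that $Q_1\circ g_r=Q_1$ and $\det g_r=T^{-n}$. We let $h\in{\rm SO}(q)$ act on $\R^{2d}$ by $(h\oplus1,(h\oplus1)^*)$, so that $\Lambda(g_r,\beta Q_2)=h_Tu_r\Lambda_T(\beta)$.

\begin{lem}\label{sl2}
Let $s=9/20$, and let $I$ be a bounded interval. Uniformly in $v\in\bigwedge\R^{2d}-\{0\}$ and in the lattice $\Lambda\subset\R^{2d}$,
\begin{align}
\int_I\hgt(\Lambda_T(\beta))^s\,d\beta&\ll T^{sn-2+\delta},\label{Y}\\
\int_\Omega\|h_Tu_rv\|^{-1/2}dr&\ll\|v\|^{-1/2},\label{H1}\\
\int_\Omega\hgt(h_Tu_r\Lambda)^{1/2}dr&\ll T^\delta\hgt(\Lambda)^{1/2}.\label{H2}
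\end{align}
\end{lem}

\begin{proof}
In a representation of ${\rm SL}(2,\R)$ with highest weights at most $m$, and for any fixed $\sigma>0$,
\begin{equation}\label{rep}
\int_{-1}^1\left\|\begin{pmatrix}T^{-1}&0\\0&T\end{pmatrix}\begin{pmatrix}1&0\\\beta&1\end{pmatrix}v\right\|^{-\sigma}d\beta\ll\max(1,T^{\sigma m-2})\|v\|^{-\sigma}.
\end{equation}
To see this (compare \cite{BGHM}), we may assume that the representation is irreducible. Then $v$ is a symmetric product of at most $m$ vectors of $\C^2$, and the norm of a product is comparable with the product of the norms. The image of a unit vector of $\C^2$ has norm $\gg T^{-1}(1+T^2|\beta-\beta_0|)$ for some real $\beta_0$. H\"older's inequality now gives (\ref{rep}).

For (\ref{Y}), write $Q_2=Q_2|_V\oplus p$. The shear by $\beta Q_2|_V$ is bounded and commutes with the scaling, so it may be discarded. What remains comes from an action of ${\rm SL}(2,\R)$ on $\R^{2d}$ by $n$ standard representations and a trivial summand. On $\bigwedge\R^{2d}$ the highest weights are at most $n$, and $sn>2$. So (\ref{rep}) and Lemma \ref{moment}(i) give (\ref{Y}).

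The elements $h_T$ and $u_r$, $r\in\R f_2$, come from an action of ${\rm SL}(2,\R)$ on $\R^{2d}$ by two three-dimensional representations and a trivial summand. Here $m=4$. Integrating first in the direction $f_2$, we get (\ref{H1}). Then Lemma \ref{moment}(i) gives (\ref{H2}).
\end{proof}

The following lemma shows how the irrationality of $K$ is used. Put $c=1/(4d)$ and
$$\Omega_T=\{r\in\Omega:g_r\text{ is }T^c\text{-fine}\}.$$

\begin{lem}\label{scales}
If $K$ is not a rational subspace, then the measure of $\Omega-\Omega_T$ tends to $0$ along some sequence $T\to\infty$.
\end{lem}

\begin{proof}
The line $\omega=\bigwedge^kK^\perp$ is irrational. We claim that there are arbitrarily large $T$ for which
\begin{equation}\label{good}
\|v\|+T\dist(v,\omega)\ge c_1T^{1/2}\quad\text{for all nonzero }v\in\textstyle\bigwedge^k\Z^d,
\end{equation}
where $c_1>0$ is a small constant. Otherwise, for every large $T$ some primitive $v_T$ violates (\ref{good}). For $T\le T'\le2T$ we have $\|v_T\wedge v_{T'}\|\ll c_1^2$, so $v_T=\pm v_{T'}$. A single vector then serves for all large $T$. It must lie in $\omega$, which is impossible. We work with $T$ satisfying (\ref{good}).

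In a tensor representation of ${\rm SO}(q)^\circ$, we have $\sup_{r\in\Omega}\|h_Tu_rv\|\gg\|v\|$. If there are no invariant vectors, this supremum is $\gg T\|v\|$. Indeed, for $v\ne0$ the span of the $u_rv$ contains a nonzero vector fixed by all $u_r$. Such a vector involves only nonnegative weights of $h_T$, and only positive weights if there are no invariants. So the supremum over $\Omega$ of the norm of the corresponding projection of $u_rv$ is a norm in $v$, and both estimates follow.

The map $g_r^*$ acts on $K^\perp$ by the dual of $h_Tu_r$, and on $V^\perp$ by the scalar $T$. For $0<j<k$ the space $\bigwedge^jK^\perp$ has no invariant vectors. Hence $\sup_r\|g_r^*v\|\gg T\|v\|$ for $v\in\bigwedge^j\R^d$ with $j\ne0,k$. For $j=k$, this supremum is $\gg\|v\|+T\dist(v,\omega)$. Thus it is $\gg T^{1/2}$ for all nonzero integer $v$ of positive degree. Since $2cd=\frac12$, Lemma \ref{moment}(ii) gives
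$$\int_\Omega\hgt(T^{-2c}g_r^*\Z^d)^{s_0}dr\ll T^\delta.$$
So this height is at most $T^c$ outside a set of measure $o(1)$. Where it is at most $T^c$, the map $g_r$ is $T^c$-fine.
\end{proof}

\begin{lem}\label{irr}
If $p$ is nondegenerate and $K$ is not rational, then (\ref{small}) holds.
\end{lem}

\begin{proof}
Two independent complex members of rank at most $4$ would force all members to have rank at most $8$. So $Q_1$ is the only such member up to a scalar. If the pencil were spanned by rational forms, $Q_1$ would therefore be proportional to a rational form, and $K$ would be rational. Hence we may assume that either no member is rational, or $Q_2$ has integer coefficients and the rational members are its rational multiples.

By the choice of $f_1$, there is $y_0\in K-\{0\}$ with $Q_2(f_1)+p(y_0)=0$. Let $w\ge0$ be positive at $f_1+y_0$ and supported in a small neighbourhood of it, on which $|Q_1|<\varepsilon$. For $v=\sum v_if_i+y$ with $y\in K$, we have, uniformly on bounded sets,
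$$T^{-2}Q_2(g_r^{-1}v)\to Q^r(v):=v_1^2Q_2(f(r))+p(y).$$
The point $f_1+y_0$ is a nonsingular zero of $Q^0$. So we can choose $\Omega$ so small that
$$J(r)=\int_\R\int w(v)e(bQ^r(v))\,dv\,db$$
is continuous and positive on $\Omega$. Put
$$S(r,\beta)=\sum_{x\in\Z^d}w(g_rx)e(\beta Q_2(x)).$$
Every $x$ occurring in this sum is nonzero and satisfies $|Q_1(x)|<\varepsilon$. We shall prove that for $\psi\in C_c(\R)$, along the sequence of Lemma \ref{scales},
\begin{equation}\label{limit2}
T^{2-n}\int_{\Omega_T}\int\psi(\beta)S(r,\beta)\,d\beta\,dr\to\int_\Omega J(r)\,dr\sum_{\beta_0Q_2\text{ rational}}\psi(\beta_0)G(\beta_0Q_2).
\end{equation}
This suffices. If no member is rational, take $\psi=\widehat\varphi$. Otherwise take $\psi=\chi$, and note that the singular series of $Q_2$ is positive, its rank being at least $5$. In both cases the limit is positive, so some $x$ in the sum has $|Q_2(x)|<\varepsilon$.

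For fixed $\beta_0$ and $R$, the range $|\beta-\beta_0|\le R/T^2$ is evaluated by Lemma \ref{fine}(iii). This produces the right side of (\ref{limit2}), which converges absolutely by Lemma \ref{minor} with $t=1$. By Lemma \ref{weyl}, $S\ll T^nH^{1/2}$, where
$$H(r,\beta)=T^{-n}\hgt(h_Tu_r\Lambda_T(\beta)).$$
Put $\mathcal H(\beta)=\int_{\Omega_T}H^{1/2}dr$, and let $I$ be an interval containing the support of $\psi$. It remains to show that, given $\varepsilon_0>0$, the integral of $\mathcal H$ over $I$, with finitely many such ranges removed, is at most $\varepsilon_0T^{-2}$ for large $T$.

Put $s=9/20$ and $\eta=c/10$. Call $\beta\in I$ {\bf major} if some rational subspace $W$ has covolume at most $T^{\eta-n}$ in $h_Tu_r\Lambda_T(\beta)$ for \emph{all} $r\in\Omega$.

\medskip
\emph{Step 1: the points that are not major.} Put $\sigma=\eta s_0$. By (\ref{H2}) and (\ref{Y}), the $\beta$ with $\hgt(\Lambda_T(\beta))\le T^{n-\sigma}$ contribute $\ll T^{-2+\delta-(1/2-s)\sigma}$. By (\ref{Y}), the other $\beta$ form a set of measure $\ll T^{-2+s\sigma+\delta}$. For $r\in\Omega_T$ we have $H\le1$, by Lemma \ref{fine}(ii) and (\ref{graph}). So if $\beta$ is not major, Lemma \ref{moment}(ii) gives
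$$\mathcal H(\beta)\le\int_\Omega H^{s_0}dr\ll T^{\delta-\sigma}.$$
Altogether, the points that are not major contribute $o(T^{-2})$.

\medskip
\emph{Step 2: the structure of a major point.} Let $\beta$ be major. By Lemma \ref{fine}(ii), $W=W_A$ for a rational form $A$, and for every $r\in\Omega_T$ the height is attained at $W_A$. By (\ref{graph}), $\den(A)\le T^\eta$, and the form $F=\beta Q_2-A$ satisfies $\|g_r^*Fg_r^{-1}\|\le T^\eta$ for all $r\in\Omega$. Evaluating at $f_1+y$, we get
$$F(f(r)+y)\ll T^{\eta-2}\qquad(r\in\Omega,\ y\in K,\ \|y\|\le1).$$
A quadratic form vanishing at all these points has $K$ in its radical, and vanishes on an open piece of the irreducible quadric $\{q=0\}$. So it is a multiple of $Q_1$. By finite-dimensionality, $F$ is within $O(T^{\eta-2})$ of a multiple of $Q_1$. Evaluating at $g_r^{-1}f_2$ shows that the multiplier is $O(T^\eta)$. Thus, if $\alpha_AQ_1+\beta_AQ_2$ is the orthogonal projection of $A$ to the pencil, then
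\begin{equation}\label{near}
A=\alpha_AQ_1+\beta_AQ_2+O(T^{\eta-2}),\qquad\alpha_A\ll T^\eta,\qquad\beta-\beta_A\ll T^{\eta-2}.
\end{equation}
Put $D_A=\den(A)(1+|\alpha_A|)^k$, so that $D_A\ll T^{5\eta}$. By (\ref{near}), the form $F\circ(1\oplus T)$ equals $(-\alpha_Aq)\oplus T^2(\beta p-A|_K)$ up to a bounded error. Hence (\ref{H1}) and (\ref{graph}) give
\begin{equation}\label{peak}
\mathcal H(\beta)\ll\big(T^n|W_A|_{\Lambda_T(\beta)}\big)^{-1/2}\ll D_A^{-1/2}\,[T^2(\beta p-A|_K)]^{-1/2}.
\end{equation}
By the second bound in (\ref{two}), applied to the single form $p$, each $A$ contributes $\ll D_A^{-1/2}T^{-2}$.

\medskip
\emph{Step 3: counting the forms $A$.} Consider those with $D\le D_A<2D$. Put $T_1=C_1D^7$, where $C_1$ is a large constant. Since $\eta\le1/360$, we have $T^{\eta-2}\le T_1^{-2}$ for large $T$.

We claim that $|\beta_A-\beta_{A'}|>2T_1^{-2}$ for distinct $A,A'$. Suppose not. The integer matrix $M=\den(A)\den(A')(A-A')$ is then a multiple of $Q_1$ of size $O(D^3)$, plus an error $O(D^2T_1^{-2})$. Its minors of order $k+1$ are $O(D^{14}T_1^{-2})$, so they vanish. As $k<n$, the matrix $M$ kills a unit vector $y\in K$. Now $Q_1y=0$ and $\|Q_2y\|\gg1$, so (\ref{near}) gives $\beta_A-\beta_{A'}\ll T^{\eta-2}$. Hence
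$$A-A'=(\alpha_A-\alpha_{A'})Q_1+O(T^{\eta-2}),$$
and therefore $\|g_r^*Mg_r^{-1}\|\ll T^{3\eta}$. For $r\in\Omega_T$ this contradicts Lemma \ref{fine}(i), and the claim follows.

So the intervals $|\beta-\beta_A|\le T_1^{-2}$ are disjoint. On each of them, (\ref{near}) and (\ref{graph}) give $\hgt(\Lambda_{T_1}(\beta))\gg T_1^n/D$. By (\ref{Y}) at the scale $T_1$, the number of these forms $A$ is $\ll D^{s+\delta}$.

\medskip
Consequently, the forms with $D_A>D_0$ contribute at most $\frac13\varepsilon_0T^{-2}$ if $D_0$ is large. The remaining forms lie in a finite set independent of $T$. By (\ref{near}), for large $T$ they belong to the pencil, so they have the shape $\beta_0Q_2$. By (\ref{peak}), outside the range $|\beta-\beta_0|\le R/T^2$ each of them contributes $\ll R^{1-n/2}T^{-2}$. Taking $R$ large proves (\ref{limit2}).
\end{proof}

When $K$ is rational, we need a fact about positive definite forms. It is essential here that the multiplier $m$ does not depend on $i$.

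\begin{lem}\label{mult}
Let $p$ be a positive definite form on $\R^n$, $n\ge5$. Let $\xi_i\in\R^n$, $T_i\to\infty$ and $\varepsilon>0$. Then there is an integer $m\ge1$ such that, for infinitely many $i$, the inequality
$$|p(z+m\xi_i)-m^2T_i^2|<\varepsilon$$
has a solution $z\in\Z^n$.
\end{lem}

\begin{proof}
If $p$ is proportional to a rational form, rescale it so that its coefficients are integers.

Suppose first that $p$ is not proportional to a rational form, or that $T_i\dist(m\xi_i,\Z^n)\to\infty$ for every $m\ge1$. We show that $m=1$ works, dropping the index $i$. Let $w\ge0$ be a bump function at a point of $\{p=1\}$, and put $S(\beta)=\sum_{x\in\Z^n+\xi}w(x/T)e(\beta p(x))$. Then
$$\sum_{x\in\Z^n+\xi}w(x/T)\varphi(p(x)-T^2)=\int\widehat\varphi(\beta)e(-\beta T^2)S(\beta)\,d\beta.$$
By Lemmas \ref{weyl} and \ref{minor}, only the ranges $|\beta-\beta_0|\le R/T^2$ with $\beta_0p$ rational matter. As $T\to\infty$ and then $R\to\infty$, the range about $0$ contributes $T^{n-2}$ times
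$$\widehat\varphi(0)\iint w(v)e(b(p(v)-1))\,dv\,db+o(1),$$
and the first term is positive. Other ranges occur only if $p$ has integer coefficients and $\beta_0=a/a'$, with $a,a'$ nonzero integers. Poisson summation modulo $a'$ shows that there
$$S(\beta)\ll T^n\sum_{l\in\Z^n}\big(1+T\|\beta_0p\xi-l/a'\|\big)^{-n-1}=o(T^n),$$
because $\dist(ap\xi,\Z^n)\gg\dist(a\det(p)\xi,\Z^n)$. So the sum is positive for large $i$, as required.

In the remaining case $p$ has integer coefficients, and $\dist(m_0\xi_i,\Z^n)\ll1/T_i$ along a subsequence, for some $m_0\ge1$. Multiply $\xi_i$ and $T_i$ by $m_0$, and reduce $\xi_i$ modulo $\Z^n$. After passing to a subsequence, we may assume that $T_i\xi_i\to\zeta\in\R^n$.

The form $p$ is isotropic over every $\Q_\ell$, and it represents all of $\Z_\ell$ when $\ell\nmid2\det p$. So there is an integer $D\ge1$ all of whose multiples are represented by $p$ over every $\Z_\ell$. We use the following classical theorem (see Pommerenke \cite{Po}). If $n\ge5$ and $N\to\infty$ through integers that are represented everywhere locally, then the equation $p(z)=N$ eventually has integer solutions, and the points $z/\sqrt N$ become equidistributed on $\{p=1\}$.

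Pass to a subsequence along which $T_i^2$ converges to some $\theta$ modulo $D$. By Weyl's theorem, there is $m\ge1$ with $\dist(m^2\theta,D\Z)<\varepsilon/2$. For large $i$, choose $N_i\in D\Z$ with $|N_i-m^2T_i^2|<\varepsilon/2$. Then choose $z_i\in\Z^n$ with $p(z_i)=N_i$, such that $z_i/T_i$ converges to a vector orthogonal to $p\zeta$. We get
$$p(z_i+m\xi_i)=N_i+m\langle pT_i\xi_i,z_i/T_i\rangle+m^2p(\xi_i)=N_i+o(1).\qedhere$$
\end{proof}

\begin{lem}\label{rat}
Suppose that $K$ is rational, $p$ is positive definite, and $Q_1$ is not proportional to a rational form. Then (\ref{small}) holds.
\end{lem}

\begin{proof}
The projection $\Gamma$ of $\Z^d$ to $V$ along $K$ is a lattice. With respect to $\Gamma$, the form $q$ is not proportional to a rational form. We first find $v_i\in\Gamma$ with $q(v_i)\to0$ and $Q_2(v_i)\to-\infty$.

For this purpose we may assume that $k=3$. Indeed, consider the three-dimensional subspaces of $V$ on which $q$ is nondegenerate and has a zero with $Q_2<0$. They form a nonempty open set. Let $y_1,y_2,y_3\in\Gamma$ span one of them, with $q(y_1)\ne0$. If $q$ were proportional to a rational form on every rational subspace in this set, then $q(y)/q(y_1)$ would be rational for all rational $y$ near $y_2$. The form $q/q(y_1)$ would then be rational, which it is not.

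For $k=3$, the orbit ${\rm SO}(q)^\circ\Gamma$ is dense in the space of lattices of the same covolume \cite{DM}. By Shah's theorem on expanding translates \cite{S2}, it follows that for every $j_0$ the lattices $h_{2^j}u_r\Gamma$, with $j\ge j_0$ and $r\in\Omega$, are dense too. Take $\Omega$ so small that $Q_2(f(r))<0$ on its closure. For every $\varepsilon_0>0$ we obtain arbitrarily large $T$, together with $r\in\Omega$ and $v\in\Gamma$, such that $\|h_Tu_rv-f_1\|<\varepsilon_0$. Then $q(v)=O(\varepsilon_0)$ and $v=T(f(r)+O(\varepsilon_0))$. This gives the vectors $v_i$.

Choose $\xi_i\in K$ with $x_i=v_i+\xi_i\in\Z^d$, and put $T_i^2=-Q_2(v_i)$. For $z\in K\cap\Z^d$,
$$Q_1(mx_i+z)=m^2q(v_i),\qquad Q_2(mx_i+z)=p(z+m\xi_i)-m^2T_i^2,$$
and $mx_i+z\ne0$. Now apply Lemma \ref{mult} to the lattice $K\cap\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $Q$ satisfies (i) and (ii). If $x\in\Z^d$ and $|Q(x)|$ is small enough, then $Q(x)=0$, so $x\in\Rad(Q)$. On the nonzero integer points of $\Rad(Q)$, any other member is bounded away from $0$. So (\ref{small}) fails. Assume from now on that there is no such $Q$.

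Suppose first that all members have rank at least $5$. We check the local conditions of Theorem \ref{many}(b). By Finsler's theorem \cite{Fi}, a real pencil in $d\ge3$ variables with no definite member has a nontrivial zero. A single rational member has a nonsingular zero over every $\Q_\ell$. If the pencil is spanned by rational forms, it has a nontrivial zero over every $\Q_\ell$, by Demyanov's theorem on pairs of forms in at least $9$ variables \cite{De}. In that case its members over $\Q_\ell$ also have rank at least $5$, since a member of rank at most $4$ would be unique up to a scalar, and hence defined over $\Q$.

Over each of the fields in question, then, the pencil has a nontrivial zero $x$, and every member is isotropic modulo its radical. If $x$ is singular, it lies in the radical of some member $P$. Let $P'$ be a nondegenerate member. The zeros of $P$ outside $\Rad(P)$ span the whole space, so one of them, $y$, has $\langle P'x,y\rangle\ne0$. For a suitable $\lambda$, the point $z=y+\lambda x$ is a common zero. It is nonsingular, because $Pz\ne0$ and $\langle Pz,x\rangle=0\ne\langle P'z,x\rangle$. Thus Theorem \ref{many} applies.

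Now suppose that $Q_1$ has rank $3$ or $4$. By Lemmas \ref{degen} and \ref{irr}, we may assume that $p$ is nondegenerate and $K$ is rational. If $p$ is indefinite, apply the theorems of Meyer and Margulis on $K$. So let $p$ be positive definite. By Lemma \ref{rat}, we may assume that $Q_1$ is rational. It satisfies (ii), so it does not satisfy (i). Hence the rational zeros of $q$ are dense in its real zeros, and there is $x\in\Z^d$ with $Q_1(x)=0$ whose $V$-component has $Q_2<0$. On the rational subspace $K\oplus\R x$, the form $Q_1$ vanishes and $Q_2$ has signature $(n,1)$. The theorems of Meyer and Margulis again give (\ref{small}).
\end{proof}

Corollary \ref{conj} is a special case of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{delta}]
Up to a scalar, at most one member has rank $k\le4$. If there is none, or if it does not satisfy (ii), then Theorem \ref{main} gives $\Delta={\rm GL}(d,\R)$. Otherwise, call this member $Q$. Then $g\notin\Delta$ iff $Q\circ g$ is proportional to a rational form satisfying (i). Such rational forms exist in each relevant signature, as is shown, up to sign, by
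$$x^2+y^2-3z^2,\qquad x^2+y^2+z^2-7w^2,\qquad x^2+y^2-3z^2-3w^2.$$
The map $g\mapsto Q\circ g$ is a submersion onto the manifold of forms with the signature of $Q$, which has dimension $kd-\binom k2$. The complement of $\Delta$ is the preimage of countably many rays, so it has the stated dimension.
\end{proof}

\section{Open Problems}

The dimension in Theorem \ref{main} is optimal, but the example in dimension $8$ is rational. The least dimension from which Gorodnik's conjecture holds remains unknown. It lies between $5$ and $9$, as the following example shows. On $\Z[i]^2\cong\Z^4$, let
$$F(z,w)=(\sqrt2z-w)(\sqrt3z-w).$$
If $z\ne0$, both factors are $\gg1/|z|$ and one of them is $\gg|z|$. So $|F|$ is bounded away from $0$ on the nonzero lattice points. Yet every form ${\rm Re}(\lambda F)$, $\lambda\ne0$, has signature $(2,2)$ and is irrational. For $d\le8$, square-root cancellation no longer beats the main term $T^{d-4}$, so the remaining dimensions seem to need a different method.

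We mention three further questions.
\begin{enumerate}
\item Is there a criterion for pencils with a member of rank $2$? By the remark after Corollary \ref{conj}, it must involve badly approximable numbers, as do the criteria in \cite{Go}.

\item Under the hypotheses of the conjecture, are the values of the pair dense in $\R^2$ when $d\ge9$? Theorem \ref{many} gives this when all members have rank at least $5$. Lemmas \ref{degen} and \ref{rat} produce only small values.

\item What is the right condition on the ranks for three or more forms? Rank at least $3$ is not enough in any dimension $d\ge5$. With $F$ as above, all members of the pencil of
$${\rm Re}\,F,\qquad{\rm Im}\,F,\qquad x_5^2+\dots+x_d^2-\pi(|z|^2+|w|^2)$$
are indefinite, irrational and of rank at least $3$, but (\ref{small}) fails.
\end{enumerate}

\end{document}
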